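# Random signs and permutations do not change the free energy of sparse antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Potts antiferromagnet on a sparse random graph or hypergraph has the same limiting free energy as the spin glass obtained by twisting its edges with random permutations of the colours. This holds at every fixed degree and every temperature. It follows that the maximum cut of a random regular graph is given by the ±J spin glass ground state, which is the antiferromagnetic half of the Zdeborová–Boettcher conjecture. We also prove the Dani–Moore–Olson conjecture that permuted and ordinary colourability have the same threshold, and we answer a question of Panchenko on colour symmetry in the Mézard–Parisi formula.

## 1. Results

Fix integers $q,k\ge2$ and a subgroup $\Gamma\le S_q$. An *edge* is a list $((v_1,g_1),\dots,(v_k,g_k))$ with $v_i\in[n]$ and $g_i\in\Gamma$. A colouring $\sigma\in[q]^n$ *violates* it if
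$$g_1\sigma(v_1)=\dots=g_k\sigma(v_k).$$
The edge is *plain* if every $g_i$ is the identity, and *twisted* if the $g_i$ are independent and uniform in $\Gamma$. Let $\mathcal E(\sigma)$ count the violated edges, and put $Z=\sum_\sigma e^{-\beta\mathcal E(\sigma)}$.

We consider two ensembles.

- The *configuration model* groups prescribed half-edges uniformly into $k$-tuples. We assume that the empirical degree law converges weakly to a law $\mu$, and that its mean converges to the finite mean of $\mu$.
- The *uniform model* has $\lfloor\alpha n\rfloor$ edges on independent uniform $k$-sets.

**Theorem 1.** In either ensemble, twist each edge independently with probability $\rho\in[0,1]$. For every $\beta\in(0,\infty)$, both $n^{-1}\log Z$ and $n^{-1}\min\mathcal E$ converge in mean and in probability. The limits are constants that depend on neither $\rho$ nor $\Gamma$.

**Corollary 2.** Fix $d\ge3$. Let $G$ be a uniform simple $d$-regular graph on an even number $n$ of vertices. Let the $J_{uv}$ be independent signs with $\mathbb P(J_{uv}=-1)=p\in[\frac12,1]$. Then
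$$\frac1n\max_{\sigma\in\{\pm1\}^n}\sum_{uv\in E(G)}J_{uv}\sigma_u\sigma_v$$
converges in probability to a constant $e_d$ that does not depend on $p$. The limit is the same under the constraint $\sum_v\sigma_v=0$. In particular, $\mathrm{MaxCut}(G)/n\to d/4+e_d/2$.

**Theorem 3.** Let $(q,k)\ne(2,2)$. There is $\alpha_*(q,k)\in(0,\infty)$ such that, for every $\Gamma$, the uniform model with all edges twisted is satisfiable with high probability if $\alpha<\alpha_*$, and unsatisfiable with high probability if $\alpha>\alpha_*$.

Comparing $\Gamma=\{1\}$ with $\Gamma=S_q$ gives two equalities of thresholds:

- graph $q$-colourability and permuted $q$-colourability, for every $q\ge3$;
- $k$-uniform hypergraph 2-colourability and NAE-$k$-SAT, for every $k\ge3$.

**Corollary 4.** In the Mézard–Parisi formula for the diluted Potts antiferromagnet [P2, Theorem 2.4], the infimum may be restricted to trials whose law is invariant under all permutations of the colours.

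### Previous results

*Cuts.* Zdeborová and Boettcher [ZB] conjectured that the constrained limit in Corollary 2 is the same for all $p\in[0,1]$. They also predicted that the antiferromagnet and the spin glass agree on other sparse ensembles. Dembo, Montanari and Sen [DMS] proved agreement up to $o(\sqrt d)$ as $d\to\infty$. At fixed degree, existence of the antiferromagnetic limits is due to [BGT, S], and the replica symmetric phase is understood [CKPZ, CLMS]. Aronow and Lopatto [AL] recently proved that maximum cut and maximum bisection agree to leading order.

Corollary 2 gives exact agreement with the spin glass at every degree. I do not treat $p<\frac12$. In particular, the minimum bisection case $p=0$ of the conjecture is not settled here.

*Thresholds.* Dani, Moore and Olson [DMO] conjectured that permuted and ordinary colourability have the same threshold. Their bounds, together with [CO, CV], place the two critical average degrees within $1+o_q(1)$ of each other. Carenini [C] proved that the $k$-SAT threshold exists. Zakharov [Z] proved that NAE-$k$-SAT and hypergraph 2-colouring each have a limiting threshold. The new assertion of Theorem 3 is equality. Its proof also gives existence, including for graph colouring.

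*Colour symmetry.* The Mézard–Parisi formula was proved for Poisson Ising models in [O1, P1], and for Poisson Potts models in [P2]. Corollary 4 is stated as open in [P2, Remark 2.5], which sketches the weaker symmetry of two-replica overlap matrices. The analogue for the dense balanced Potts glass is due to Bates and Sohn [BS].

### Method

Jagannath and Sen [JS] compare cut problems on two ensembles by interpolating between constrained spin models. They express the derivative through overlaps, determine its behaviour, and send $\beta\to\infty$. Their Appendix C uses the Guerra–Toninelli argument [GT] to show that the constrained value is concave in the magnetization.

We run this scheme at fixed degree, where the derivative measures the colour asymmetry of *all* multi-overlaps. We therefore constrain a richer magnetization: the empirical law of spins together with hierarchical random fields attached to them. By concavity, it can be held at a $\Gamma$-invariant value at no cost. This yields colour-symmetric identities of Ghirlanda–Guerra type, which force the derivative to vanish.

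Gluing colour-permuted copies of a system also appears in [AL]. In Section 3, the idea of shifting branching depths by one level, combined with a martingale bound and induction on leaves, comes from [O1] (see the account in [X]). Section 6 adapts the idea of a deletion estimate from [O2] and the clause replacement of [F, AM]. All the versions needed here are proved below.

## 2. Hierarchical averages

Fix $r\ge2$, and put $\delta=1/r$ and $\zeta_l=l\delta$. Let $\omega=(\omega_1,\dots,\omega_r)$ range over a product of finite sets. Write $\mathrm{Av}$ for a uniform average. For a function $H(\omega)$, define
$$H_r=H,\qquad H_{l-1}=\zeta_l^{-1}\log \mathrm{Av}_{\omega_l}e^{\zeta_lH_l},\qquad \mathcal T(H)=H_0.\tag{2.1}$$
The map $\mathcal T$ is monotone and convex, commutes with adding constants, and is additive over independent systems. Bounding a maximum by a sum at each level gives
$$\mathcal T\big(\max_{a\le A}H^a\big)\le\max_{a\le A}\mathcal T(H^a)+r^2\log A.\tag{2.2}$$
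The *path law* of $H$ samples each $\omega_l$, given its predecessors, with density $e^{\zeta_l(H_l-H_{l-1})}$.

A *tree* is a finite rooted tree of height at most $r$. It is *full* if all its leaves have depth $r$. Write $|v|$ for the depth of $v$ and $c(v)$ for its number of children. Write $b(S)$ for the number of *branching* vertices of $S$, those with $c(v)\ge2$.

Given a tree $S$, assign a history $\omega^v=(\omega_1,\dots,\omega_{|v|})$ to each vertex by letting the children of a vertex extend its history independently according to the path law. Denote expectation by $\langle\cdot\rangle_S$. The marginal on a rooted subtree is the law of that subtree.

Let $S+v$ be $S$ with a fresh path attached from $v$ down to depth $r$. Its endpoint is the *new leaf*; if $|v|=r$, the new leaf is $v$ itself. Put
$$a_S(v)=\zeta_{|v|}-c(v)\zeta_{|v|+1}.$$
These weights sum to zero and are positive only at leaves. Hence $\sum_v|a_S(v)|$ is at most twice the number of leaves. A vertex with one child has weight $-\delta$.

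**Lemma 2.1.** Under $H+t\theta$, for any function $f$ of the histories on $S$,
$$\frac{d}{dt}\langle f\rangle_S=\sum_{v\in S}a_S(v)\,\langle f\,\theta(\omega^{\rm new})\rangle_{S+v}.\tag{2.3}$$

*Proof.* By backward induction, the derivative of $(H+t\theta)_l$ is the conditional mean of $\theta$ given the first $l$ levels. Call its value at $v$ by $\theta_v$. The logarithmic derivative of the density on $S$ is
$$\sum_{v\ne\text{root}}\zeta_{|v|}(\theta_v-\theta_{\text{parent}(v)})=\sum_va_S(v)\theta_v.\qquad\square$$

Grow a full tree $T$ from a path by adding its leaves in any order. The product of the weights used is
$$w(T)=\prod_{v\text{ branching}}\ \prod_{c=1}^{c(v)-1}(\zeta_{|v|}-c\,\zeta_{|v|+1}).$$
If $T$ has at most $j$ leaves and $0<\eta<1$, then
$$|w(T)|\le j^j\delta^{b(T)},\qquad |w(T)|\ge\eta^j\delta^{b(T)}\ \text{ if all branching depths are at least }\eta r.\tag{2.4}$$

**Lemma 2.2.** The numbers $P_j(T)=|w(T)|/(j-1)!$ form a probability law on full trees with $j$ numbered leaves. For $0\le\theta\le1$ and $0\le u<1$,
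$$\mathcal T(H+\log(1-u\theta))-\mathcal T(H)=-\sum_{j\ge1}\frac{u^j}{j}\sum_TP_j(T)\Big\langle\prod_{a=1}^j\theta(\omega^a)\Big\rangle_T.\tag{2.5}$$

*Proof.* In a full tree with $j$ leaves, each leaf has weight $1$. The other weights are negative and sum to $-j$. The first claim follows by induction.

Let $-\psi(u)$ be the left side of (2.5), and put $\theta_u=\theta/(1-u\theta)$, so that $\partial_u\theta_u=\theta_u^2$. Under $H+\log(1-u\theta)$ we claim that
$$\psi^{(j)}(u)=\sum_T|w(T)|\Big\langle\prod_{a=1}^j\theta_u(\omega^a)\Big\rangle_T.$$
This holds for $j=1$. When we differentiate again, the derivatives of the factors $\theta_u$ cancel the leaf terms of (2.3). The remaining terms give the formula for $j+1$.

Thus $\psi$ and all its derivatives are nonnegative on $[0,1)$. By Bernstein's theorem on absolutely monotone functions, $\psi$ equals its Taylor series there. $\square$

## 3. Identities that force colour symmetry

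A *system* consists of a random function $H$, a random nonempty finite set $\mathcal F$, and colours $\sigma_i(\omega)\in[q]$ for $i\in\mathcal F$. Write $\mathbb E$ for the average over this disorder, and $E_S=\mathbb E\langle\cdot\rangle_S$. We omit $S$ when it is clear. On $\mathbb R^{\mathcal F}$ use the inner product $x\cdot y=\mathrm{Av}_i\,x_iy_i$.

A *pattern* $U$ is a full tree with a colour $s_a$ at each leaf $a$, taken up to isomorphism. Its *multi-overlap* is
$$R_U=\mathbf 1\cdot Y^U,\qquad Y^U_i=\prod_a\mathbf 1\{\sigma_i(\omega^a)=s_a\}.$$
For $g\in\Gamma$, the pattern $gU$ has the same tree and the colours $gs_a$.

Let $P$ be a pattern with leaves numbered $0,\dots,j$, where $j<r$. Let $S$ be a tree with a marked leaf $0$ at depth $r$. For a bounded function $f$ of the disorder and the histories on $S$, define
$$\Lambda_P(f)=\sum_{v_1,\dots,v_j}\ \prod_{i=1}^ja_{S_{i-1}}(v_i)\ E_{S_j}[fR_P].\tag{3.1}$$
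Here $S_0=S$, and $S_i=S_{i-1}+v_i$ has new leaf numbered $i$. The sum is over sequences for which the leaves $0,\dots,j$ span a copy of the numbered tree of $P$. We evaluate $R_P$ on that copy.

To express $\Lambda_P$ as a derivative, let $\mathcal X$ be the set of sign arrays $x=(x_l^{ab})$ with $1\le l\le r$ and $0\le a<b<r$. We call these *marks*, and adjoin $x_l$ to the variable $\omega_l$. For functions $y,\theta$ on $\mathcal X\times[q]$, put
$$G(f;y,\theta)=\mathbb E\,\mathrm{Av}_{i\in\mathcal F}\big\langle f\,\theta(x,\sigma_i)\big\rangle_S^{H+y(x,\sigma_i)},$$
where $\theta$ is evaluated at leaf $0$.

**Lemma 3.1.**

(a) $\Lambda_P(f)$ is a signed sum of at most $2^{r^2}$ terms
$$\partial_{t_1}\cdots\partial_{t_j}G\Big(f;\sum_{a=1}^jt_a\theta_a,\theta_0\Big)\Big|_{t=0},\qquad \theta_a(x,s)=\chi_a(x)\mathbf 1\{s=s_a\}.$$
The signs and the functions $\chi_a:\mathcal X\to\{\pm1\}$ depend only on the numbered tree of $P$.

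(b) Suppose $f$ depends only on a rooted subtree containing leaf $0$. Then $\Lambda_P(f)$ can be computed with that subtree in place of $S$. In particular, $\Lambda_P(1)=w(P)ER_P$.

(c) Suppose $S$ is full, and $b'$ branching vertices of $P$ lie at depths where $S$ does not branch. Then $|\Lambda_P(f)|\le C\delta^{b'}E|f|$, where $C$ depends only on the numbers of leaves.

*Proof.* (a) Given integers $\ell_{ab}\in[0,r]$, take $\chi_a=\prod_{b\ne a}x^{ab}_{\ell_{ab}}$, where pairs are unordered and $x_0^{ab}=1$. Iterate (2.3). At $t=0$ the marks are uniform and independent of everything else. Averaging over them gives the factor $\prod_{a<b}\mathbf 1\{a\wedge b\ge\ell_{ab}\}$, where $a\wedge b$ is the depth of the last common ancestor. Now use $\mathbf 1\{a\wedge b=\ell\}=\mathbf 1\{a\wedge b\ge\ell\}-\mathbf 1\{a\wedge b\ge\ell+1\}$ for each pair.

(b) This holds for $G$, and so for $\Lambda_P$ by (a).

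(c) Each of the $b'$ vertices becomes branching at some step. At that step, $v_i$ has one child and lies at a branching depth of $P$. There are boundedly many such vertices, each of weight $-\delta$. Every other step has bounded total absolute weight. Sum over the possible positions of the $b'$ special steps, and use $E_{S_j}|f|=E_S|f|$. $\square$

Call a system *$r$-good* if
$$|\Lambda_P(R_S)-\Lambda_P(1)ER_S|\le e^{-r},\qquad|\Lambda_{gP}(1)-\Lambda_P(1)|\le e^{-r}\tag{3.2}$$
for all $g\in\Gamma$ and all patterns $P,S$ with at most $r$ leaves, with any numbering and marking.

**Proposition 3.2.** Fix $j$ and $g\in\Gamma$. Uniformly over $r$-good systems,
$$\sum_{T\text{ pattern with }j\text{ leaves}}\delta^{b(T)}E|R_T-R_{gT}|\longrightarrow0\qquad(r\to\infty).$$

*Proof.* Choose an arbitrary $r$-good system for each $r$. Consider patterns with at most $j$ leaves. Give a pattern $U$ the mass $\delta^{b(U)}$, and a pair $(U,l)$ with $0\le l<r$ the mass $\delta^{b(U)+1}$. There are $O(r^b)$ patterns with $b$ branching vertices, so the total masses are bounded.

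Call a nonnegative quantity *negligible* if its sum against these masses tends to zero. By Hölder's inequality, square roots and fourth roots of negligible quantities are negligible.

**Step 1: two approximations.** All conditional expectations below also condition on the disorder. Let $h(U)$ be the depth of the first branching vertex of $U$, with $h(U)=r$ for a path. The *trunk* is the part of $U$ down to that depth.

Let $X^U$ be the conditional mean of $Y^U$ given the history on the trunk. For $l\le h(U)$, let $M_l^U$ be the conditional mean of $X^U$ given the first $l$ levels. For $l<h(U)$, put
$$\kappa(U,l)=E\big[((X-M_l^U)\cdot(X'-M^U_l))^2\big],$$
where $X,X'$ are conditionally independent copies of $X^U$ given the first $l$ levels. This is the mean squared Hilbert–Schmidt norm of the conditional covariance operator of $X^U$.

Suppose $h=h(U)<r$. Let $U_1,\dots,U_c$ be the patterns obtained by keeping the trunk and one of the subtrees below it. Coordinatewise,
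$$Y^U=\prod_iY^{U_i},\qquad X^U=\prod_iM_h^{U_i}.$$
Write $\|x\|^2=E[x\cdot x]$. Set $A=B=0$ on paths, and define recursively
$$A(U)=\sum_i\big[A(U_i)+\kappa(U_i,h)^{1/4}\big],\qquad B(U)=\sum_i\big[B(U_i)+\|M_{h+1}^{U_i}-M_h^{U_i}\|\big].$$

Let $W\in[0,1]^{\mathcal F}$ be conditionally independent of the histories below the trunk, given the trunk. Then
$$E|W\cdot(Y^U-X^U)|\le A(U).\tag{3.3}$$
To see this, replace the factors $Y^{U_i}$ one at a time, first by $X^{U_i}$ and then by $M_h^{U_i}$. The first replacement costs at most $A(U_i)$, by induction. For the second, condition on the trunk, on $W$ and on the other factors. The conditional variance is at most the operator norm of the covariance, and hence at most its Hilbert–Schmidt norm. So this replacement costs at most $\kappa(U_i,h)^{1/4}$.

Call $U$ *$\eta$-separated* if its branching depths lie in $[\eta r,r-2]$ and no two of them differ by exactly one. The other patterns have total mass $O(\eta+\delta)$. For separated $U$, let $U^+$ be obtained by increasing every branching depth by one. Then $U$ and $U^+$ have no branching depth in common. The map $U\mapsto U^+$ is injective and preserves mass.

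Since $X^{U^+}=\prod_iM_{h+1}^{U_i^+}$ and conditional expectation is a contraction, induction gives
$$\|X^{U^+}-X^U\|\le B(U),\tag{3.4}$$
where both vectors are evaluated along one path.

Orthogonality of martingale increments gives $\delta\sum_h\|M^V_{h+1}-M^V_h\|\le\sqrt\delta$ for every pattern $V$. Also, $U$ is determined by $(h,U_1,\dots,U_c)$, and $b(U)=1+\sum_ib(U_i)$. Hence $B$ is negligible. For the same reason, $A$ is negligible on patterns with at most $j$ leaves once $\kappa$ is negligible on patterns with fewer than $j$ leaves.

**Step 2: $\kappa$ is negligible.** We use induction on $j$, so we may assume that $A$ is negligible. Let $U$ be $\eta$-separated, and let $\eta r\le l<h=h(U)$.

Let $P$ consist of two copies of $U$ whose trunks split at depth $l$. Number the leaves of the first copy first. Let $S$ be built in the same way from $U^+$, with the marked leaf in the first copy. Let $X,X'$ be the values of $X^U$ on the two trunks of $S$, and put $f=X\cdot X'$. By (3.3) and (3.4),
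$$E|R_S-f|\le2A(U^+)+2B(U).\tag{3.5}$$

We compute $\Lambda_P(\varphi)$ for $\varphi\in\{1,f\}$. By Lemma 3.1(b), we may keep only the marked path and the second trunk down to depth $h$.

The remaining leaves of the first copy of $U$ have forced attachment vertices, whose weights multiply to $w(U)$. The first leaf of the second copy can be attached in three ways:

- at the fork, with weight $\zeta_l-2\zeta_{l+1}$;
- on the second trunk at a depth strictly between $l$ and $h$, with weight $-\delta$;
- at the tip of the second trunk, with weight $\zeta_h$.

The other leaves of the second copy are then forced, and contribute another factor $w(U)$. Write $M_i'$ for $M_i^U$ on the second trunk. Summation by parts gives
$$\Lambda_P(\varphi)=w(U)^2\,E\Big[\varphi\ X\cdot\Big(\sum_{i=l+1}^h\zeta_i(M_i'-M_{i-1}')-\delta M_l'\Big)\Big].$$

Given the first trunk, $(X\cdot M'_i)_{l\le i\le h}$ is a martingale ending at $f$. Hence $\Lambda_P(1)\le0$, and
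$$\frac{\Lambda_P(f)}{w(U)^2}\ge\eta\,E\big[(X\cdot(X'-M_l'))^2\big]-\delta\ge\eta\,\kappa(U,l)-\delta.$$
The last inequality follows by centring $X$ conditionally on the second trunk.

On the other hand, (3.2) and $\Lambda_P(1)\le0$ give $\Lambda_P(R_S)\le e^{-r}$ when $r\ge2j$. Apply Lemma 3.1(c) to $R_S-f$ with $b'=2b(U)$. With (2.4) and (3.5), this yields
$$\eta\,\kappa(U,l)\le\delta+C\eta^{-2j}\big(A(U^+)+B(U)+r^{2j}e^{-r}\big).$$
The right side is negligible. The excluded pairs have mass $O(\eta+\delta)$, and $\kappa\le1$. Letting $r\to\infty$ and then $\eta\to0$ completes the induction.

**Step 3: symmetry.** Let $T$ be $\eta$-separated. Take $P=T$ and $S=T^+$, and let $f=\mathbf 1\cdot X^T$ on the marked path. Then $E|R_S-f|\le A(T^+)+B(T)$. Computing on the marked path alone gives
$$\Lambda_T(f)=w(T)Ef^2,\qquad\Lambda_T(1)=w(T)Ef.$$
So (3.2), (2.4) and Lemma 3.1(c) imply
$$Ef^2-(Ef)^2\le C\eta^{-j}\big(A(T^+)+B(T)+r^je^{-r}\big).$$
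By (3.3), $E|R_T-ER_T|$ is therefore negligible on separated patterns. The same holds for $gT$. The second inequality in (3.2) gives $|ER_T-ER_{gT}|\le\eta^{-j}r^je^{-r}$. Apply the triangle inequality, and let $r\to\infty$ and then $\eta\to0$. $\square$

## 4. A constraint that costs nothing

Fix $\beta$, $\rho$, $r$, a number $\varepsilon\in(0,\frac14)$, and a finite list of degrees with sum $D\ge1$. Take $N$ copies of this list, so that there are $DN$ half-edges. The model has
$$m=\lfloor(D-2\varepsilon)N/k\rfloor\ \text{ edges}\qquad\text{and}\qquad p=\lfloor\varepsilon N\rfloor\ \textit{ probes}.$$
Of the edges, $\lfloor\rho m\rfloor$ are twisted. An edge has $k$ *slots*, and a probe has one. Map the slots to half-edges by a uniform injection. The set $\mathcal F$ of unused half-edges has size at least $\varepsilon N$. Each half-edge carries the colour of its vertex.

Let $\tau\in(0,1/r]$, and let $\mathcal Y$ be the set of all functions $\mathcal X\times[q]\to\tau\{-r,\dots,r\}$. Probe $i$ has an independent uniform label $y_i\in\mathcal Y$, which is part of the disorder. It also has its own marks $x_i\in\mathcal X$, and it sees the colour $s_i$ of its vertex. The variable $\omega_l$ consists of the level-$l$ marks of all probes. The last variable $\omega_r$ also includes $\sigma$.

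Put
$$H^0=-\beta\mathcal E(\sigma)+\sum_{i\le p}y_i(x_i,s_i),\qquad L=\frac1N\sum_{i\le p}\mathbf 1_{(y_i,x_i,s_i)}\in\mathbb R^{\mathcal Y\times\mathcal X\times[q]}.$$
For a nonnegative vector $\lambda$ of total mass at most $\varepsilon$, define, with the Euclidean norm,
$$H^\lambda=H^0-N|L-\lambda|^2,\qquad F_N=\mathbb E\mathcal T(H^0),\qquad\Phi_N(\lambda)=\mathbb E\mathcal T(H^\lambda)\le F_N.$$
Adding, deleting or changing one edge or probe changes either Hamiltonian by $O(1)$ in supremum norm.

The group $\Gamma$ acts on labels by $(gy)(x,s)=y(x,g^{-1}s)$, and on triples by $g(y,x,s)=(gy,x,gs)$. Renaming the colours shows that $\Phi_N(g\lambda)=\Phi_N(\lambda)$.

We will use Lemma 2.2 in the following form, with $u=1-e^{-\beta}$. On a tree with $j$ numbered leaves, each half-edge displays a word in $[q]^j$. Suppose the slots of a new edge are placed independently, and each displays the word $s$, after its permutation is applied, with probability $Q_s$. Then the mean change in $\mathcal T$ from adding the edge is
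$$-\sum_{j\ge1}\frac{u^j}j\sum_TP_j(T)\Big\langle\sum_{s\in[q]^j}Q_s^k\Big\rangle_T.\tag{4.1}$$
For uniform placement in $\mathcal F$, a plain edge has $Q_s=R_s$, the multi-overlap with colours $s$. A twisted edge has $Q_s=\bar R_s:=\mathrm{Av}_{g\in\Gamma}R_{gs}$. Sampling without replacement from a set of size of order $N$ changes (4.1) by $O(1/N)$.

**Lemma 4.1.** Fix $I$. Let $N=N_1+\dots+N_I$ with $\pi_a=N_a/N\ge1/(2I)$. Then
$$\Phi_N\Big(\sum_a\pi_a\lambda_a\Big)\ge\sum_a\Phi_{N_a}(\lambda_a)-O(\sqrt N),\qquad F_N\ge\sum_aF_{N_a}-O(\sqrt N).$$

*Proof.* Put $\lambda=\sum_a\pi_a\lambda_a$. Divide the vertices into blocks, block $a$ containing $N_a$ copies of the list. An *allocation* assigns each slot to a block. Let $\Psi$ be the mean of $\mathcal T(H^\lambda)$ when the slots are injected uniformly into their assigned blocks.

On allocations that fit into the blocks, $\Psi$ is $O(1)$-Lipschitz in Hamming distance. Indeed, we can couple two injections by placing the slots with different allocations last.

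Consider two random allocations, made by independent choices with probabilities $\pi_a$. In the first, each probe and each whole edge chooses a block. In the second, each slot chooses a block. Pass from the first to the second one edge at a time. At every stage, each block has at least $\varepsilon N_a/2$ unused half-edges, except with exponentially small probability. We may discard these exceptions, since $|H^\lambda|=O(N)$.

At a given step, condition on everything but the edge being changed. Let $Q^a$ be the word distribution of one of its slots placed in block $a$. The step replaces $\sum_a\pi_a(Q_s^a)^k$ in (4.1) by $(\sum_a\pi_aQ_s^a)^k$. By convexity, the mean of $\Psi$ decreases by at most $O(1/N)$.

The second allocation and the allocation induced by a uniform injection are both exchangeable. Their block counts have the same means and have variances $O(N)$. So they can be coupled to differ in $O(\sqrt N)$ slots on average. Thus the second allocation gives $\Phi_N(\lambda)+O(\sqrt N)$.

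In the first allocation, adding and deleting $O(\sqrt N)$ edges and probes on average produces independent models of sizes $N_a$. For their union, $L=\sum_a\pi_aL_a$, and so
$$N|L-\lambda|^2\le\sum_aN_a|L_a-\lambda_a|^2.$$
Monotonicity and additivity of $\mathcal T$ give the first inequality. Omitting the penalty gives the second. $\square$

The de Bruijn–Erdős theorem [BE] says that $F_N/N$ has a limit if $F_{N+N'}\ge F_N+F_{N'}-O(\sqrt{N+N'})$ whenever $\frac12\le N/N'\le2$. So the limit exists here, and it is finite because $F_N=O(N)$.

**Lemma 4.2.** As $N\to\infty$ through multiples of $|\Gamma|$, there are $\Gamma$-invariant vectors $\lambda_N$ with $F_N-\Phi_N(\lambda_N)=o(N)$.

*Proof.* Work first at size $N'=N/|\Gamma|$. The vector $L$ has polynomially many possible values, and $H^0$ is the maximum of $H^\lambda$ over these values.

Each $\mathcal T(H^\lambda)$ changes by $O(1)$ under a transposition of half-edges, or a change of one label or twist. Azuma's inequality, a union bound and (2.2) therefore give a deterministic $\lambda$ with
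$$\Phi_{N'}(\lambda)\ge F_{N'}-O(\sqrt{N\log N}).$$
Apply Lemma 4.1 to $|\Gamma|$ equal blocks with the vectors $g\lambda$, $g\in\Gamma$. For $\lambda_N=\mathrm{Av}_g\,g\lambda$ we obtain
$$\Phi_N(\lambda_N)\ge|\Gamma|F_{N'}-o(N)=F_N-o(N).\qquad\square$$

**Lemma 4.3.** For each $r$ we can choose $\tau$, and then $\gamma>0$, so that the following holds for large $N$. Consider the model with any numbers of plain and twisted edges totalling at most $m$. If $\lambda$ is $\Gamma$-invariant and $F_N-\Phi_N(\lambda)\le\gamma N$ in this model, then the system $(H^\lambda,\mathcal F)$ is $r$-good.

*Proof.* Write $\approx$ for equality up to an error that tends to zero uniformly as $\gamma\to0$ and $N\to\infty$, with $r,\tau,\varepsilon$ fixed.

Add one more probe, and use a superscript $+$ for the resulting model. The function
$$t\mapsto\mathbb E\mathcal T\big(H^{0,+}-tN|L^+-\lambda|^2\big)$$
is convex, and it decreases by at most $\gamma N+O(1)$ on $[0,1]$. Its derivative at $t=1$ therefore gives
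$$E^+|L^+-\lambda|^2\le\gamma+O(1/N),\tag{4.2}$$
where $E^+$ refers to $H^{\lambda,+}$.

Expanding the square shows that
$$H^{\lambda,+}=H^\lambda+y_{p+1}(x_{p+1},s_{p+1})+\xi,\qquad|\xi|\le2|L^+-\lambda|+1/N.$$
Thus $\xi$ is bounded and $E^+|\xi|\approx0$.

We can remove $\xi$ as follows. Let $a(t)$ be the mean of $|\xi|$ under $H^{\lambda,+}-t\xi$. By (2.3), $|a'|\le2\|\xi\|_\infty a$, so $a(t)\approx0$ on $[0,1]$. By (2.3) again, removing $\xi$ changes the mean of a bounded function on a tree with at most $r$ leaves by an amount $\approx0$.

Let $f=R_S$ or $f=1$. Let $f^+$ be its version for the unused half-edges of the $+$ model, so that $|f-f^+|=O(1/N)$. Fix $y\in\mathcal Y$ and $|\theta|\le1$. The probes are exchangeable, and $f^+$ is symmetric in them. Hence, evaluating $\theta$ and $L^+$ at the marked leaf,
$$E_S^+\big[f^+\mathbf 1\{y_{p+1}=y\}\theta(x_{p+1},s_{p+1})\big]=\frac N{p+1}E_S^+\Big[f^+\sum_{x,s}L^+(y,x,s)\theta(x,s)\Big].$$

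The extra probe is uniform in $\mathcal F$. Using (4.2) and removing $\xi$, we get
$$G(f;y,\theta)\approx\bar f\ \frac{|\mathcal Y|}{\varepsilon}\sum_{x,s}\lambda(y,x,s)\theta(x,s),\qquad\bar f=\mathrm{Av}_{y'\in\mathcal Y}G(f;y',1).$$
Since $\bar1=1$ and $\lambda$ is invariant, it follows that
$$G(f;y,\theta)\approx\bar f\,G(1;y,\theta),\qquad G(1;gy,g\theta)\approx G(1;y,\theta).\tag{4.3}$$
Also $|\bar f-Ef|\le2r^2\tau$, by (2.3).

Replace each derivative in Lemma 3.1(a) by a forward difference of step $\tau$. Only labels in $\mathcal Y$ occur. The error is at most $C_r\tau$, because (2.3) bounds all derivatives of order at most $r$ by a constant depending only on $r$.

By (4.3), both left sides of (3.2) are then at most $C'_r\tau$ plus a term $\approx0$. Choose $\tau$ with $C_r'\tau<e^{-r}/2$, then $\gamma$ small, and then $N$ large. $\square$

## 5. Proofs of Theorem 1 and the corollaries

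**Proof of Theorem 1.** Work first in the setting of Section 4, with $\tau$ and $\gamma$ from Lemma 4.3 and $N$ a multiple of $|\Gamma|$. Divide $[0,\rho]$ into finitely many intervals of length at most $\gamma/(4\beta D)$.

For each interval, apply Lemma 4.2 at its left endpoint to obtain $\lambda$. Keep this $\lambda$ fixed, and cross the interval by twisting one edge at a time. Changing or deleting an edge changes $F_N-\Phi_N(\lambda)$ by at most $2\beta$. So for large $N$, at every step, the model with the current edge deleted satisfies the hypothesis of Lemma 4.3. It is therefore $r$-good.

By (4.1), twisting the current edge changes $\Phi_N(\lambda)$ by
$$\sum_{j\ge1}\frac{u^j}j\sum_TP_j(T)\,E_T\sum_s\big(R_s^k-\bar R_s^k\big)+O(1/N).\tag{5.1}$$
The $j$th term has absolute value at most $u^j/j$. Moreover,
$$|R_s^k-\bar R_s^k|\le k\,\mathrm{Av}_g|R_s-R_{gs}|.$$
By (2.4), Proposition 3.2 and dominated convergence, the series in (5.1) is bounded in absolute value by a number $\vartheta_r$ that tends to zero as $r\to\infty$. This number depends only on $r,q,k,\beta$.

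To pass back from $\Phi_N$ to $F_N$, consider an interval $[\rho',\rho'']$. At its left endpoint $F_N=\Phi_N(\lambda)+o(N)$, and everywhere $F_N\ge\Phi_N(\lambda)$. Hence
$$F_N(\rho'')\ge F_N(\rho')-(\rho''-\rho')DN\vartheta_r-o(N).$$
Repeat the argument with $\lambda$ chosen at the right endpoint, untwisting the edges. This gives the same inequality with $F_N(\rho')$ and $F_N(\rho'')$ exchanged. Summing over the intervals,
$$\lim_{N\to\infty}N^{-1}|F_N(\rho)-F_N(0)|\le D\vartheta_r.$$

Now remove the probes and fill in the missing edges. This costs $O(\varepsilon N)$, uniformly in $r$, because $|y|\le1$. Making the number of twisted edges binomial costs $O(\sqrt N)$. Since $\zeta_r=1$, we have $\mathcal T(-\beta\mathcal E)=\log Z-n\log q$. Let $r\to\infty$ and then $\varepsilon\to0$. It follows that $n^{-1}\mathbb E\log Z$ converges, to a limit independent of $\rho$, for repetitions of any finite degree list.

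For general degrees, $\mathbb E\log Z$ changes by $O(1+\|\mathbf d-\mathbf d'\|_1)$ between degree sequences $\mathbf d$ and $\mathbf d'$. To see this, compare both with $\mathbf d\wedge\mathbf d'$. First delete the surplus edges. Then remove the surplus half-edges one at a time, moving any displaced slot to a uniform unused half-edge.

For every $\varepsilon'>0$, our degree sequences are, after reordering, eventually within $\varepsilon'n$ in $\ell^1$ of repetitions of one finite list. This proves convergence of the means in the configuration model. Azuma's inequality gives concentration.

If all slots choose independent uniform vertices, then conditionally on the degrees we have a configuration model. The empirical degree law converges to $\mathrm{Poisson}(k\alpha)$. Only $O(1)$ edges on average repeat a vertex, so the result holds for the uniform model. It also holds for a $\mathrm{Poisson}(\alpha n)$ number of edges.

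The model at $\rho=0$ does not involve $\Gamma$. Finally, the bound $|\beta^{-1}\log Z+\min\mathcal E|\le\beta^{-1}n\log q$ gives the statement about ground states. $\square$

**Proof of Corollary 2.** Take $q=k=2$, $\Gamma=S_2$ and $\rho=2(1-p)$. Then $\sum J_{uv}\sigma_u\sigma_v=dn/2-2\mathcal E(\sigma)$. Theorem 1 gives the unconstrained statement in the configuration model.

For the constraint, use the ordinary Gibbs measure on bisections, leaving $\varepsilon n$ half-edges unused. The Taylor series of the logarithm gives (4.1) and (5.1), with $j$ independent samples in place of the trees. Jensen's inequality gives $\sum_s\bar R_s^k\le\sum_sR_s^k$. So twisting edges lowers the mean constrained value of $\log Z$ by at most $O(1)$ in total.

Letting $\varepsilon\to0$ and $\beta\to\infty$, the mean constrained minimum of $\mathcal E$ at $\rho$ is at most its value at $0$, plus $o(n)$. By [AL, Theorem 5.4], the mean maximum cut and mean maximum bisection of the regular configuration model differ by $o(n)$. Together with Theorem 1, this shows that the constrained and unconstrained minima differ by $o(n)$ in mean for every $\rho$.

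The configuration model is simple with probability bounded away from zero. Hence convergence in probability transfers to $G$. $\square$

**Proof of Corollary 4.** A trial in [P2] consists of increasing parameters in $(0,1)$ and a measurable map $h$ from $[0,1]^r$ to probability vectors on $[q]$. Let $\mathcal T$ now denote the recursion (2.1) with these parameters and with uniform variables on $[0,1]$. By the standard identity for Ruelle cascades, the functional is
$$\mathcal P=\mathbb E\,\mathcal T\Big[\log\sum_{a=1}^q\prod_{\nu\le\Delta}\Big(1-u\prod_{i<k}m_a^{\nu,i}\Big)\Big]-\alpha(k-1)\,\mathcal T\Big[\log\Big(1-u\sum_{a=1}^q\prod_{i\le k}m_a^i\Big)\Big].$$
Here $\Delta\sim\mathrm{Poisson}(k\alpha)$, and the vectors $m$ are values of $h$ at independent arguments. Theorem 2.4 of [P2] states that the plain model has limiting free energy $\phi=\inf\mathcal P$.

Theorem 2.3 of [P2] gives the corresponding lower bound for any bounded clause law. For edges twisted by $S_q$, it says that the limiting free energy is at least $\inf\mathcal P^{\rm tw}$. In $\mathcal P^{\rm tw}$, each vector $m$ is permuted by an independent uniform permutation, and these permutations are averaged outside $\mathcal T$. By Theorem 1, $\phi\ge\inf\mathcal P^{\rm tw}$.

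Given a trial, add a new first level with a small parameter $\zeta$. Put $h'(z_0,z)=g(z_0)h(z)$, where $g(z_0)$ is uniform in $S_q$. This trial has a colour-invariant law.

As $\zeta\downarrow0$, we have $\zeta^{-1}\log Ee^{\zeta X}\to EX$ for bounded $X$. By dominated convergence in $\Delta$, $\mathcal P(h')\to\mathcal P^{\rm tw}(h)$. So the infimum over invariant trials is at most $\phi$, and hence equals $\phi$. $\square$

## 6. From zero energy density to satisfiability

Assume $(q,k)\ne(2,2)$, and fix $\nu>0$ with $1+\nu<q(k-1)/k$. The other notation in this section is local.

A *random edge* on a vertex set has $k$ independent uniform pairs $(v,g)$. It is ignored if it repeats a vertex. A *partial colouring* may leave vertices blank, and an edge with a blank vertex is not violated. Let $\mathcal S$ be a set of partial colourings of $[n-1]$. A list of conditions *kills* $\mathcal S$ if every member of $\mathcal S$ violates at least one of them.

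An *arm* is a list of $k-1$ pairs $(v_i,g_i)\in[n-1]\times\Gamma$. It *points to* the colour $c$ under $\sigma$ if $g_i\sigma(v_i)=c$ for all $i$. A list of arms *blocks* $\mathcal S$ if, for every $\sigma\in\mathcal S$ and every colour $c$, some arm points to $c$.

Let $p_D(\mathcal S)$ be the probability that $D$ independent uniform arms block $\mathcal S$. Let $s_t(\mathcal S)$ be the probability that a $\mathrm{Poisson}(t)$ number of random edges on $[n-1]$ does not kill $\mathcal S$.

**Lemma 6.1.** For $0<t\le n$,
$$p_D(\mathcal S)\,s_t(\mathcal S)\le CD^{2q}t^{-1-\nu},$$
where $C$ depends only on $q,k,\nu$.

*Proof.* We may assume $\mathcal S\ne\emptyset$ and $p=p_D(\mathcal S)>0$. Then $D\ge q$.

Put $a=2p^{-1/q}$. For a list $\mathbf u$ of $j\le D$ arms, let $p(\mathbf u)$ be the probability that its random completion to $D$ arms blocks $\mathcal S$. Choose $\mathbf u$ to maximize $p(\mathbf u)a^{-j}$. The empty list gives $p>a^{-q}$, so $j<q$. By maximality, adding any $i$ arms multiplies $p(\mathbf u)$ by at most $a^i$.

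Take $D-j$ groups, each of $M=\lceil10qDa\rceil$ independent arms. Let $W$ count the ways to choose one arm from each group so that, together with $\mathbf u$, they block $\mathcal S$. Two choices sharing exactly $i$ arms both succeed with probability at most $a^ip(\mathbf u)^2$. Hence
$$\frac{\mathbb EW^2}{(\mathbb EW)^2}\le(1+a/M)^D\le e^{1/(10q)},\qquad\text{so}\qquad\mathbb P(W=0)\le\frac1{10q}.$$

Do this independently for each colour $c$, and impose on each arm in its groups the condition "this arm does not point to $c$". If $W>0$ for every colour, these conditions kill $\mathcal S$. Indeed, for any $\sigma\in\mathcal S$ there is a colour $c$ to which no arm of $\mathbf u$ points, because $j<q$. Some arm of the blocking completion for $c$ must then point to $c$.

Adding extra conditions if necessary, we have $A$ independent conditions that kill $\mathcal S$ with probability at least $9/10$, where
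$$k^2\le A\le CD^2p^{-1/q}.$$

Put $\epsilon=1/(4A)$ and $b=2\epsilon^{-1/(k-1)}\log(1/\epsilon)$. Put $t_0=Ab$, and suppose for now that $t_0\le n$. Then $\epsilon^{1/(k-1)}\ge k^2/(n-1)$. We replace the conditions one at a time by independent batches of $\mathrm{Poisson}(b)$ random edges.

At each replacement, fix all the other conditions and batches. Let $\mathcal S'$ be the set that survives them. If it is empty, nothing is lost. Otherwise, let $c$ be the colour of the current condition. Let $x$ be the fraction of pairs $(v,g)$ with $g\sigma(v)=c$ for every $\sigma\in\mathcal S'$.

The current condition kills $\mathcal S'$ with probability $x^{k-1}$. If $x^{k-1}\ge\epsilon$, a single random edge kills $\mathcal S'$ with probability at least
$$x^k-\binom k2\frac{x^{k-1}}{n-1}\ge\frac{x^k}2.$$
The batch then kills it with probability at least
$$1-e^{-bx^k/2}\ge1-\epsilon^{\,x^{k-1}}\ge(1-\epsilon)x^{k-1}.$$
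In every case the replacement loses at most $\epsilon$ in killing probability.

So a $\mathrm{Poisson}(t_0)$ number of edges kills $\mathcal S$ with probability at least $9/10-1/4>1/2$. Therefore $s_t\le2^{-\lfloor t/t_0\rfloor}$ for $t\le n$. This bound is trivially true when $t_0>n$ as well.

Finally, $t_0\le CA^{k/(k-1)}\log(4A)$, so $t_0^{1+\nu}\le CA^q\le CD^{2q}/p$. The lemma follows from $s_t\le C(t_0/t)^{1+\nu}$. $\square$

Let random edges on $[n]$ arrive at rate one. Let $Y_s$ be the least number of vertices whose deletion makes the instance at time $s$ satisfiable.

**Lemma 6.2.** For fixed $\alpha>0$, all $\varepsilon\in(0,1)$ and large $n$,
$$\int_0^{\alpha n}\mathbb P(1\le Y_s\le\varepsilon n)\,ds\le C_\alpha\,n\,\varepsilon^{\nu/(2+\nu)}.$$

*Proof.* Let $Y^v$ be the same process with vertex $v$ deleted. Suppose $Y_s=Y_{s+t}\ge J$. Then every vertex $v$ in an optimal deletion set at time $s+t$ satisfies $Y^v_s=Y^v_{s+t}=Y_s-1$. By symmetry,
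$$J\,\mathbb P(Y_s=Y_{s+t}\ge J)\le n\,\mathbb P(Y^n_s=Y^n_{s+t}<Y_s).$$

Condition on the edges that avoid vertex $n$ up to time $s$. Let $\mathcal S$ be the set of their satisfying partial colourings with $Y_s^n$ blanks. The event on the right requires two conditionally independent events:

- The edges containing $n$ exactly once at time $s$ give arms that block $\mathcal S$. Here we normalize each edge so that its permutation at $n$ is the identity. The arms are then independent and uniform, and their number is Poisson with mean at most $k\alpha$.
- The edges avoiding $n$ that arrive in $(s,s+t]$ do not kill $\mathcal S$. Their number is Poisson with mean in $[t/2,t]$.

Lemma 6.1 gives, for $s\le\alpha n$ and $t\le n$,
$$\mathbb P(Y_s=Y_{s+t}\ge J)\le C(n/J)\,t^{-1-\nu}.$$

The process $Y$ is nondecreasing. At each of its levels, $Y_s=Y_{s+t}$ holds except during the last $t$ units of time. So the mean time spent in $[J,2J)$ before time $\alpha n$ is at most
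$$Jt+Cn(n/J)t^{-1-\nu}.$$
With $t=(n/J)^{2/(2+\nu)}$, this is at most $Cn(J/n)^{\nu/(2+\nu)}$. Sum over the powers of two $J\le\varepsilon n$. $\square$

**Proof of Theorem 3.** Let $e(\alpha)$ be the limit of $n^{-1}\min\mathcal E$ in the uniform model. It is nondecreasing, and by Theorem 1 it does not depend on $\Gamma$. Set
$$\alpha_*=\sup\{\alpha:e(\alpha)=0\}.$$
For small $\alpha$, all but $o(n)$ edges lie in tree components, so $\alpha_*>0$. A Chernoff bound and a union bound over colourings, with $\Gamma=S_q$, give $\alpha_*<\infty$.

If $\alpha>\alpha_*$, then $e(\alpha)>0$, and the instance is unsatisfiable with high probability.

Now let $\alpha<\alpha'<\alpha''<\alpha_*$. Deleting one vertex from each violated edge shows that $Y_{\alpha''n}/n\to0$ in probability. By monotonicity and Lemma 6.2,
$$(\alpha''-\alpha')\,\mathbb P\big(Y_{\alpha'n}\ge1,\ Y_{\alpha''n}\le\varepsilon n\big)\le C\varepsilon^{\nu/(2+\nu)}.$$
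Let $n\to\infty$ and then $\varepsilon\to0$. This gives $\mathbb P(Y_{\alpha'n}\ge1)\to0$. With high probability, at least $\alpha n$ edges without repeated vertices have arrived by time $\alpha'n$. So the uniform model at density $\alpha$ is satisfiable with high probability. $\square$

The same threshold holds for simple graphs and hypergraphs, because the probability that no $k$-set is repeated is bounded away from zero.

## References

[AL] P. M. Aronow, P. Lopatto. Maximum cut and maximum bisection in random regular graphs. arXiv:2609.19057.

[AM] E. Abbe, A. Montanari. On the concentration of the number of solutions of random satisfiability formulas. *Random Structures Algorithms* 45 (2014).

[BE] N. G. de Bruijn, P. Erdős. Some linear and some quadratic recursion formulas II. *Indag. Math.* 14 (1952).

[BGT] M. Bayati, D. Gamarnik, P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. *Ann. Probab.* 41 (2013).

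[BS] E. Bates, Y. Sohn. Parisi formula for balanced Potts spin glass. *Comm. Math. Phys.* 405 (2024).

[C] G. Carenini. Electronic Colloquium on Computational Complexity, Report 2026/229.

[CKPZ] A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová. Information-theoretic thresholds from the cavity method. *Adv. Math.* 333 (2018).

[CLMS] A. Coja-Oghlan, P. Loick, B. Mezei, G. Sorkin. The Ising antiferromagnet and max cut on random regular graphs. *SIAM J. Discrete Math.* 36 (2022).

[CO] A. Coja-Oghlan. Upper-bounding the $k$-colorability threshold by counting covers. *Electron. J. Combin.* 20 (2013).

[CV] A. Coja-Oghlan, D. Vilenchik. Chasing the $k$-colorability threshold. FOCS 2013.

[DMO] V. Dani, C. Moore, A. Olson. Tight bounds on the threshold for permuted $k$-colorability. APPROX–RANDOM 2012.

[DMS] A. Dembo, A. Montanari, S. Sen. Extremal cuts of sparse random graphs. *Ann. Probab.* 45 (2017).

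[F] E. Friedgut. Sharp thresholds of graph properties, and the $k$-SAT problem. *J. Amer. Math. Soc.* 12 (1999).

[GT] F. Guerra, F. Toninelli. The thermodynamic limit in mean field spin glass models. *Comm. Math. Phys.* 230 (2002).

[JS] A. Jagannath, S. Sen. On the unbalanced cut problem and the generalized Sherrington–Kirkpatrick model. arXiv preprint, 2017.

[O1] OpenAI. The Mézard–Parisi formula for diluted spin glasses. Preprint, github.com/openai/math, 2026.

[O2] OpenAI. Computing the random 3-SAT threshold. Preprint, github.com/openai/math, 2026.

[P1] D. Panchenko. The Mézard–Parisi formula. arXiv:2610.39545.

[P2] D. Panchenko. The Mézard–Parisi formula for diluted Potts models. arXiv:2611.20345.

[S] J. Salez. The interpolation method for random graphs with prescribed degrees. *Combin. Probab. Comput.* 25 (2016).

[X] Y. Xie. What the machine invented: mining new mathematical instruments from OpenAI's October 2026 release of AI-generated mathematics. arXiv:2610.17090, §9.4.1.

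[Z] P. Zakharov. Threshold existence for random NAE-$k$-SAT and random hypergraph 2-colourability. arXiv:2611.01338.

[ZB] L. Zdeborová, S. Boettcher. A conjecture on the maximum cut and bisection width in random regular graphs. *J. Stat. Mech.* (2010), P02020.
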